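\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
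\newcommand{\eps}{\varepsilon}

\title{Reasonable bounds for three-dimensional corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subset of $[N]^3$ containing no configuration $\bx$, $\bx+d\be_1$, $\bx+d\be_2$, $\bx+d\be_3$ with $d\neq0$ has density at most $1/\log_K N$ for large $N$, where $\log_K$ is the $K$-fold iterated logarithm and $K$ is an absolute constant. This gives the first reasonable bound, in the sense of Gowers, in the multidimensional Szemer\'edi theorem for a pattern that does not lie in a plane. The proof uses neither hypergraph regularity nor an inverse theorem for the directional norms attached to the problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Roth \cite{R53} and Szemer\'edi \cite{Sz75} find arithmetic progressions in dense sets of integers. Furstenberg and Katznelson \cite{FK78} showed that a dense subset of $\Z^D$ contains a homothetic copy of any finite pattern, and Bergelson and Leibman \cite{BL96} extended this to polynomial patterns. Gowers proved Szemer\'edi's Theorem with a density bound involving only two logarithms \cite{Go98,Go01}. He asked for ``reasonable'' bounds, meaning bounds with a fixed number of iterated logarithms, in the multidimensional and polynomial theorems as well \cite{Go01,Go01b}.

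In more than one dimension, most of what is known concerns three-point patterns. Shkredov \cite{Sh06} obtained a reasonable bound for the planar corner $(x,y)$, $(x+d,y)$, $(x,y+d)$, and Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} improved it to a quasipolynomial one. Kravitz, Kuca and Leng \cite{KKL24a} established box-norm control for all multidimensional polynomial progressions, and in \cite{KKL24b} they used it to transfer Shkredov's theorem to corners with polynomial side length. For four points, Peluse \cite{Pel24} treated L-shaped configurations in $\mathbb F_p^n\times\mathbb F_p^n$. Transference arguments need a bound for a linear pattern as their input, so the linear problem also limits progress on the polynomial one.

The basic open case is the \emph{three-dimensional corner}
\begin{equation}\label{E: corner}
(x,y,z),\quad (x+d,y,z),\quad (x,y+d,z),\quad (x,y,z+d),
\end{equation}
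of which every four-point pattern is a linear image; see \cite{Pel24} and \cite[Section 4.2]{Pel23}. The hypergraph regularity method \cite{FR02,Go07,NRS06,RS04} gives density bounds for \eqref{E: corner} that decay more slowly than $1/\log^*N$. A reasonable bound has been known only for the coloring version of the problem \cite{JLLOS}.

Let us indicate where the difficulty lies. Put $(x_1,x_2,x_3)=(x,y,z)$ and $x_0=-x-y-z$. The counting operator for \eqref{E: corner} is controlled by box norms, whose obstructions are products of functions of two of the variables $x_0,\ldots,x_3$. For planar corners the obstructions are functions of one variable, and Fourier analysis makes these behave independently. Functions of two variables satisfy many more relations. For an arbitrary $\theta:\Z\to\R/\Z$ we have
\begin{equation}\label{E: star}
\theta(x_0)x_1+\theta(x_0)x_2+\theta(x_0)x_3=-\theta(x_0)x_0.
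\end{equation}
If $f(s,t)=\phi(s+t)-\psi(s)-\psi(t)$, with $\psi$ arbitrary and $\phi$ odd, then
\begin{equation}\label{E: cycle}
f(x_0,x_1)+f(x_2,x_3)=f(x_1,x_2)+f(x_3,x_0).
\end{equation}
Neither relation disappears on passing to subprogressions. Classifying approximate relations of this kind is an inverse problem for directional uniformity norms, whose difficulty is documented in \cite{Au13,Pel24}.

We show that no classification is needed. Write $\exp_K$ and $\log_K$ for the $K$-fold iterated exponential and logarithm.

\begin{theorem}\label{T: main}
There exists an absolute constant $K\in\N$ such that the following holds. Let $\alpha\in(0,1/2]$ and $N\geq\exp_K(1/\alpha)$. Then every set $A\subseteq[N]^3$ with $|A|\geq\alpha N^3$ contains a configuration \eqref{E: corner} with $d\neq0$.
\end{theorem}

The constant $K$ is effective, and we have not tried to make it small. The theorem settles Gowers' problem for all linear patterns with at most four points, in any dimension.

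\begin{corollary}\label{C: four points}
Let $D\in\N$ and $\bv_1,\bv_2,\bv_3\in\Z^D$, and let $N\geq\exp_K(2)$. If $A\subseteq[N]^D$ contains no configuration $\bx$, $\bx+d\bv_1$, $\bx+d\bv_2$, $\bx+d\bv_3$ with $d\neq0$, then
\[
|A|\ll_{D,\bv_1,\bv_2,\bv_3}\frac{N^D}{\log_KN}.
\]
\end{corollary}

\begin{proof}
For $\bx\in\Z^D$, the set $A_\bx=\{\bn\in[N]^3:\bx+n_1\bv_1+n_2\bv_2+n_3\bv_3\in A\}$ contains no corner, so $|A_\bx|\leq N^3/\log_KN$. It is nonempty for $O_{D,\bv_1,\bv_2,\bv_3}(N^D)$ values of $\bx$, and $\sum_\bx|A_\bx|=N^3|A|$.
\end{proof}

Our argument stops at four points. Corners in four or more dimensions remain open, and we explain one obstacle at the end of the next section.

\section{Proof strategy}\label{S: strategy}

View $A$ as a subset of the hyperplane $X=\{\bx\in\Z^4:x_0+\cdots+x_3=0\}$. A corner corresponds to a point $\by\in\Z^4\setminus X$ whose four projections to $X$ along the coordinate axes lie in $A$. Weak regularity provides six colorings $\tau_{ab}(x_a,x_b)$ with $M$ colors, one for each edge of a tetrahedron. It also provides four weights $g_0,\ldots,g_3$, where $g_l$ is the density of $A$ given the three colors on the face opposite $l$. The density of corners is then close to the average of $\Lambda_\tau=g_0g_1g_2g_3$ over a box in $\Z^4$.

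On $X$, the average of $\Lambda_\tau$ is easily seen to be $\gg\alpha^5$. We need a lower bound off $X$. This bound must not depend on $M$, because $M$ is exponentially large in the accuracy of the approximation. We obtain it in two steps.

The first step changes the colorings while staying on $X$. Consider a planar corner
\[
\bz,\qquad \bz'=\bz+d(\be_2-\be_1),\qquad \bz''=\bz+d(\be_3-\be_1)
\]
with $\tau_{13}(\bz')=\tau_{13}(\bz)$ and $\tau_{12}(\bz'')=\tau_{12}(\bz)$. Take the six colors of $\bz$ and replace the color of the edge $01$ by $\tau_{01}(\bz')=\tau_{01}(\bz'')$. Each face of the resulting color pattern is colored like the corresponding face of $\bz$, $\bz'$ or $\bz''$. So if $\Lambda_\tau$ is large at these three points, then the new pattern has large weight, whether or not any point of $X$ realizes it. In Section \ref{S: planar} we construct a measure on such corners that gives every dense set a mass independent of $M$. This allows us to resample the color of the edge $01$ at a cost independent of $M$.

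The resampled color is biased, because $d$ was chosen by looking at $\tau_{12}$ and $\tau_{13}$. The bias, however, has a special form. It belongs to an algebra of functions that we call \emph{simple}, whose typical member is $a(x_1)b(x_0)e(\theta(x_1)x_0)$. Section \ref{S: one edge} turns this into a dichotomy for a simple approximation $\rho$ to $\tau_{01}$: either $\rho$ can replace $\tau_{01}$ while the average over $X$ stays large, or there is a better simple approximation. We must also keep $\rho$ nearly constant on our planar corners. For this we record only the approximate \emph{value} of $\rho$, so the number of colors in the planar problem does not depend on the complexity of $\rho$. As a result, that complexity grows polynomially from one iteration to the next, and the final tower has bounded height.

The second step, in Section \ref{S: leaving}, moves off $X$. The definition of a simple function treats its two variables differently, so we must orient the edges of the tetrahedron. We do so in such a way that no vertex has three outgoing edges, which excludes \eqref{E: star}. The Cauchy--Schwarz inequality then shows that any remaining relation forces the maps $\theta$ to be locally linear. Such relations do disappear on subprogressions. Section \ref{S: proof} combines the two steps in an increment argument.

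\subsection{Comparison with previous approaches}

The encoding of corners as simplices comes from the hypergraph approach \cite{FR02,So04}, and the weak regularity argument is that of Frieze and Kannan \cite{FK99}. For planar corners, the analogue of $\Lambda_\tau$ was studied by Chu \cite{Chu11}, Mandache \cite{Ma21} and Berger \cite{Be21}. There the colorings depend on one variable and our first step is unnecessary.

Tiling a structured set by copies of a large configuration is the method of Ajtai and Szemer\'edi \cite{AS74} and of the Polymath proof of the density Hales--Jewett theorem \cite{Po12}. Those arguments restrict to a tile at each iteration, and each restriction costs at least one logarithm. We use tiles only to define a measure, and we restrict only to boxes of polynomial size. Unlike Shkredov \cite{Sh06} and Peluse \cite{Pel24}, we never need a pseudorandom structured set containing $A$.

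The functions $a(s)b(t)e(\theta(s)t)$ are the obstructions for the $U^2\times U^1$ norm, which appears in \cite{KKL24b,Pel24}. Working in an algebra of dual functions, and using polynomial approximation to stay inside it, follows Green and Tao \cite{GT08}, Tao \cite{Tao06} and Gowers \cite{Go10}. The linearization of $\theta$ in Lemma \ref{L: linearize} is Gowers' argument from \cite{Go98}. The new ingredients are the resampling step and the choice of orientation.

The two deep inputs are the quasipolynomial corners theorem \cite{JLLOS} and the bound of Bhangale, Khot, Liu and Minzer \cite{BKLM} for combinatorial lines of length three. Both enter only through Proposition \ref{P: planar}. An extension to four-dimensional corners would need, among other things, a three-dimensional version of that proposition, and our proof of it does not work with Theorem \ref{T: main} as the input.

\section{Definitions and preliminaries}\label{S: definitions}

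\subsection{Basic notation}

We write $[N]=\{1,\ldots,N\}$ and $[\pm N]=\{-N,\ldots,N\}$. We put $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. A function is \emph{$1$-bounded} if its modulus is at most $1$. On $\R^M$ we use the inner product $\langle\cdot,\cdot\rangle$, the Euclidean norm $|\cdot|$ and the $\ell^1$ norm $\|\cdot\|_1$. Two probability distributions are \emph{$\eta$-close} if their total variation distance is at most $\eta$. From now on all implied constants are absolute.

For $Z\geq2$, the symbol $\CT(Z)$ denotes a positive quantity that is at most $\exp_K(Z)$ for some absolute constant $K$. As with $O(\cdot)$, the constant may change between occurrences. Such quantities are closed under a bounded number of sums, products, exponentiations and compositions.

\subsection{Corners and colorings}

Let $\be_0,\ldots,\be_3$ be the standard basis of $\Z^4$, and set
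\[
X=\{\bx\in\Z^4:x_0+x_1+x_2+x_3=0\},\qquad X_N=X\cap[\pm N]^4.
\]
For $\by\in\Z^4$ let $\pi_l\by=\by-(y_0+y_1+y_2+y_3)\be_l$. This point lies in $X$ and does not depend on $y_l$. A set $A\subseteq X$ is \emph{corner-free} if no $\by\in\Z^4\setminus X$ has $\pi_l\by\in A$ for all four values of $l$. In the coordinates $(x_1,x_2,x_3)$, this says that $A$ contains no configuration \eqref{E: corner} with $d\neq0$.

Let $\nu_N$ be the uniform probability measure on $X_N$, and put
\[
w_N(s,t)=\one_{[\pm N]^2}(s,t)\Bigl(1-\frac{|s+t|}{2N+1}\Bigr).
\]
For $a\neq b$, exactly $(2N+1)w_N(s,t)$ points of $X_N$ have $(x_a,x_b)=(s,t)$. It follows that
\begin{equation}\label{E: pair marginal}
\E_{\bx\in X_N}f(x_a,x_b)=\kappa_N\E_{s,t\in[\pm N]}f(s,t)w_N(s,t),\qquad \kappa_N:=\frac{(2N+1)^3}{|X_N|}\in\Bigl[1,\frac32\Bigr],
\end{equation}
and that
\begin{equation}\label{E: single marginal}
\nu_N(x_a=s)\geq\frac1{2(2N+1)}\qquad\text{for all }s\in[\pm N].
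\end{equation}
We often use that the translate of $\nu_N$ by $\bv\in X$ is $O(\max_i|v_i|/N)$-close to $\nu_N$.

We orient the edges of the tetrahedron on $\{0,1,2,3\}$ as
\[
\CE=\{(1,0),\ (2,0),\ (3,0),\ (1,2),\ (2,3),\ (3,1)\}.
\]
If a function $u_e$ on $\Z^2$ is attached to the edge $e=(a,b)$, then $u_e(\by)$ means $u_e(y_a,y_b)$.

\begin{definition}[Colorings and weights]
Let $\Delta_M\subseteq\R^M$ be the set of probability distributions on $[M]$. A \emph{fractional coloring} is a map $u:\Z^2\to\Delta_M$, with coordinates $u^1,\ldots,u^M$. We regard a coloring $\Z^2\to[M]$ as a fractional coloring whose values are vertices of $\Delta_M$.

A \emph{weight} is a product $g=g_0g_1g_2g_3$, where $g_l:[M]^{\CE}\to[0,1]$ depends only on the colors of the three edges not containing $l$. Given a weight $g$ and fractional colorings $u=(u_e)_{e\in\CE}$, we set
\[
\Lambda_u(\by)=\sum_{c\in[M]^{\CE}}g(c)\prod_{e\in\CE}u_e^{c_e}(\by)\in[0,1]\qquad(\by\in\Z^4).
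\]
\end{definition}

\subsection{Quoted results}

A \emph{planar corner} is a triple $p$, $p+(j,0)$, $p+(0,j)$ in $\Z^2$ with $j\neq0$. We denote it by $(p,j)$.

\begin{theorem}[{\cite[Theorem 1.1]{JLLOS}}]\label{T: JLLOS}
There is $c>0$ such that every subset of $[n]^2$ without a planar corner has density $\ll\exp(-c(\log n)^{1/600})$.
\end{theorem}

A \emph{combinatorial line} in $\{0,1,2\}^m$ is a triple of words, not all equal, that in each coordinate either agree or read $(0,1,2)$. There are fewer than $4^m$ of them.

\begin{theorem}[{\cite[Theorem 1]{BKLM}}]\label{T: BKLM}
There is $c>0$ such that, for large $m$, every subset of $\{0,1,2\}^m$ without a combinatorial line has density $\ll(\log_4m)^{-c}$.
\end{theorem}

The next statement combines the Balog--Szemer\'edi--Gowers theorem with Freiman's theorem for torsion-free groups; see \cite{Ch02} and \cite[Chapters 2 and 5]{TV06}.

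\begin{theorem}\label{T: Freiman}
Let $H\geq2$, and let $\Gamma\subseteq\Z^2$ be a finite nonempty set with at least $|\Gamma|^3/H$ solutions to $\gamma_1+\gamma_2=\gamma_3+\gamma_4$. Then there is a proper generalized arithmetic progression $P$ of rank at most $H^{O(1)}$ such that $|P|\leq\exp(H^{O(1)})|\Gamma|$ and $|\Gamma\cap P|\geq H^{-O(1)}|\Gamma|$.
\end{theorem}

We also use Dirichlet's theorem on simultaneous approximation, and the following weak form of Heilbronn's theorem \cite{He48}, valid for all $\psi\in\R$ and $Z\geq1$:
\begin{equation}\label{E: Heilbronn}
\min_{1\leq k\leq Z}\|k^2\psi\|\ll Z^{-1/3}.
\end{equation}

\subsection{Simple functions}

\begin{definition}[Simple function]\label{D: simple}
Let $B>0$. A function $\phi:\Z^2\to\R$ is \emph{$B$-simple} if there are a finite probability space $\Omega$, a measure-preserving permutation $T$ of $\Omega$, and $1$-bounded functions $F,G,H:\Z\times\Omega\to\R$ such that
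\[
\phi(s,t)=B\E_{\omega\in\Omega}F(t,\omega)\,G(s,\omega)\,H(s,T^t\omega).
\]
A function with values in $\R^M$ is $B$-simple if each of its coordinates is.
\end{definition}

There is no restriction on the size of $\Omega$. A $B$-simple function is also $B'$-simple for every $B'\geq B$.

\begin{lemma}[Properties of simple functions]\label{L: simple}
Let $\phi$ be $B$-simple and let $\phi'$ be $B'$-simple.
\begin{enumerate}[(i)]
\item $\phi+\phi'$ is $(B+B')$-simple and $\phi\phi'$ is $BB'$-simple.
\item A real $1$-bounded function of $s$ alone, or of $t$ alone, is $1$-simple.
\item For every map $\sigma:\Z\to\Z$ and all $t_0,q\in\Z$, the function $\phi(\sigma(s),t_0+qt)$ is $B$-simple.
\item If $F,G,H:\Z^2\to\R$ are $1$-bounded, then $\one_{[\pm N]}(t)\sum_{r\in[\pm N]}F(t,r)G(s,r)H(s,r+t)$ is $(4N+1)$-simple. In particular, $w_N$ is $2$-simple.
\end{enumerate}
\end{lemma}

\begin{proof}
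For (i), take the disjoint union of the two spaces, with masses proportional to $B$ and $B'$, and their product, respectively. For (ii), take $\Omega$ to be a point. For (iii), use the permutation $T^q$ and the functions $F(t_0+qt,\omega)$, $G(\sigma(s),\omega)$ and $H(\sigma(s),T^{t_0}\omega)$. For (iv), identify $\Omega=\Z/(4N+1)\Z$ with $[\pm2N]$, let $Tr=r+1$, and set $F=0$ outside $[\pm N]^2$. No wraparound occurs on the support of $F$. The function $(2N+1)w_N$ is obtained from $F=1$, $G(s,r)=\one_{[\pm N]}(s)$ and $H(s,r)=\one_{[\pm N]}(s+r)$.
\end{proof}

The next lemma improves a simple approximation at a cost that is polynomial in $B$.

\begin{lemma}[Energy decrement]\label{L: decrement}
Let $\delta\in(0,1]$ and $B\geq1$. Let $u,\rho:\Z^2\to\Delta_M$ and $D:\Z^2\to\R^M$. Suppose that $\rho$ and $D$ are $B$-simple, that $|D^i|\leq w_N$ for every $i$, and that
\[
\E_{s,t\in[\pm N]}\langle u-\rho,D\rangle(s,t)\geq\delta.
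\]
Then there is a $(2B)^{O(M^3/\delta^3)}$-simple fractional coloring $\rho'$ such that, for $a\neq b$,
\[
\E_{\bx\in X_N}|u-\rho'|^2(x_a,x_b)\leq\E_{\bx\in X_N}|u-\rho|^2(x_a,x_b)-\frac{\delta^2}{8M}.
\]
\end{lemma}

\begin{proof}
Let $k=\lceil4/\delta\rceil$ and $\widetilde D=D\sum_{0\leq j<k}(1-w_N)^j$. This function is $B_1$-simple with $B_1=3^kB$, its coordinates are $1$-bounded, and
\[
|w_N\widetilde D^i-D^i|\leq w_N(1-w_N)^k\leq1/k.
\]
Since $\|u-\rho\|_1\leq2$, it follows from \eqref{E: pair marginal} that $\E_{X_N}\langle u-\rho,\widetilde D\rangle\geq\delta/2$. Hence $z=\rho+\frac{\delta}{2M}\widetilde D$ satisfies
\[
\E_{X_N}|u-z|^2\leq\E_{X_N}|u-\rho|^2-\frac{\delta^2}{4M}.
\]

It remains to map $z$, which takes values in $[-2,2]^M$, back to $\Delta_M$ by a polynomial. Let $n=\lceil32M^2/\delta^2\rceil$. At each point of $\Z^2$, let $\widehat z$ be the average of $n$ independent random vectors in $\{-2,2\}^M$, each with independent coordinates and mean $z$. Let $\rho'$ be the expectation of the point of $\Delta_M$ nearest to $\widehat z$. The nearest-point map is $1$-Lipschitz and fixes $u$, so pointwise
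\[
|u-\rho'|^2\leq\E|u-\widehat z|^2\leq|u-z|^2+4M/n\leq|u-z|^2+\delta^2/(8M).
\]
Each coordinate of $\rho'$ is a combination, with coefficients in $[0,1]$, of $2^{nM}$ products of $nM$ factors $\frac12\pm\frac14z^i$. Each factor is $B_1$-simple, so $\rho'$ is $(2B_1)^{nM}$-simple.
\end{proof}

\section{A measure on monochromatic planar corners}\label{S: planar}

The point of the following proposition is that $\Phi(\beta)$ does not depend on the number of colors, and that the measure does not depend on the set $S$.

\begin{proposition}\label{P: planar}
For each $\beta\in(0,1/2]$ there exists $\Phi(\beta)\in(0,1)$ with $1/\Phi(\beta)=\CT(1/\beta)$ such that the following holds. For every $R\in\N$ there is $L=\CT(R/\beta)$ such that, for each coloring $\chi:[L]^2\to[R]$, there is a measure $\lambda_\chi$ on the monochromatic planar corners in $[L]^2$ with these properties.
\begin{enumerate}[(i)]
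\item The image of $\lambda_\chi$ under each of the three maps sending a corner to one of its vertices is at most the uniform probability measure on $[L]^2$.
\item If $S\subseteq[L]^2$ and $|S|\geq\beta L^2$, then the corners contained in $S$ have $\lambda_\chi$-measure at least $\Phi(\beta)$.
\end{enumerate}
\end{proposition}

Put $v_0=(0,0)$, $v_1=(1,0)$ and $v_2=(0,1)$. An \emph{$m$-tile} is a set
\[
\{p+d_1v_{i_1}+\cdots+d_mv_{i_m}:(i_1,\ldots,i_m)\in\{0,1,2\}^m\}
\]
consisting of $3^m$ distinct points. Its parametrization sends combinatorial lines to planar corners.

\begin{lemma}\label{L: tiles}
Let $m\in\N$ and $\sigma\in(0,1/8]$. There is $L=\CT(m/\sigma)$ such that every subset of $[L]^2$ of density at least $\sigma$ contains an $m$-tile.
\end{lemma}

\begin{proof}
Set $\sigma_1=\sigma$ and $q_1=1$. Given $\sigma_i$, Theorem \ref{T: JLLOS} provides $n_i\leq\exp((\log(1/\sigma_i))^{O(1)})$ such that every subset of $[n_i]^2$ of density at least $\sigma_i/8$ contains a corner. Put
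\[
\sigma_{i+1}=\frac{\sigma_i}{4n_i^3},\qquad q_{i+1}=n_iq_i,\qquad L=q_{m+1}.
\]
Then $\log(1/\sigma_{i+1})\leq(\log(1/\sigma_i))^{O(1)}$, so $\log L\leq(\log(1/\sigma))^{\exp(O(m))}$.

Suppose that $S_i\subseteq[L]^2$ has density at least $\sigma_i$. Each point of $S_i$ lies in $n_i^2$ of the $4L^2$ grids $z+q_i[n_i]^2$ with $z\in\{1-L,\ldots,L\}^2$. So $S_i$ has average density at least $\sigma_i/4$ in these grids, and it has density at least $\sigma_i/8$ in at least $\sigma_iL^2/2$ of them. Each such grid contains a corner of $S_i$, and a corner lies in at most $n_i^2$ grids. By the pigeonhole principle there is $d_i=q_ij_i$, with $0<|j_i|<n_i$, for which
\[
S_{i+1}=\{p:\ p,\ p+d_iv_1,\ p+d_iv_2\in S_i\}
\]
has density at least $\sigma_{i+1}$.

Start from the given set $S_1$ and take $p\in S_{m+1}$. All the points $p+\sum_kd_kv_{i_k}$ lie in $S_1$. To see that they are distinct, consider a sum $\sum_k\epsilon_kd_k$ with $\epsilon_k\in\{0,\pm1\}$ not all zero. If $k$ is least with $\epsilon_k\neq0$, then the sum is nonzero modulo $q_{k+1}$.
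\end{proof}

\begin{proof}[Proof of Proposition \ref{P: planar}]
By Theorem \ref{T: BKLM}, there is $m=\CT(1/\beta)$ such that every subset of $\{0,1,2\}^m$ of density at least $\beta/2$ contains a combinatorial line. Take $L$ from Lemma \ref{L: tiles} with $\sigma=\beta/(4R)$. Any set of more than $\beta L^2/4$ points contains a monochromatic $m$-tile. We can therefore choose disjoint monochromatic $m$-tiles greedily until at most $\beta L^2/4$ points are uncovered.

Give mass $4^{-m}L^{-2}$ to each combinatorial line of each tile. A point lies in at most one tile, so (i) holds. If $|S|\geq\beta L^2$, then $S$ has relative density at least $\beta/2$ in at least $3^{-m}\beta L^2/4$ tiles, and each of these contains a line lying in $S$. So (ii) holds with $\Phi(\beta)=12^{-m}\beta/4$.
\end{proof}

\section{Resampling one edge}\label{S: one edge}

We now carry out the first step described in Section \ref{S: strategy}. It is essential that $\beta'$ depends only on $\beta$, and that the exponent $C_1$ does not depend on $B$.

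\begin{proposition}\label{P: one edge}
For each $\beta\in(0,1/2]$ there exists $\beta'\in(0,\beta]$ with $1/\beta'=\CT(1/\beta)$, and for each $M\in\N$ there exists $C_1=\CT(M/\beta)$, such that the following holds. Let $N\geq C_1$, let $g$ be a weight, and let $u=(u_f)_{f\in\CE}$ be fractional colorings with
\[
\E_{\bx\in X_N}\Lambda_u(\bx)\geq\beta.
\]
Let $e\in\CE$, let $B\geq1$, and let $\rho$ be a $B$-simple fractional coloring attached to $e$. Then at least one of the following holds.
\begin{enumerate}[(i)]
\item The tuple $\widetilde u$ obtained from $u$ by replacing $u_e$ with $\rho$ satisfies $\E_{X_N}\Lambda_{\widetilde u}\geq\beta'$.
\item There is a $(2B)^{C_1}$-simple fractional coloring $\rho'$ such that
\[
\E_{X_N}|u_e-\rho'|^2\leq\E_{X_N}|u_e-\rho|^2-\beta'/M.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The orientation of the other five edges plays no role, so we may relabel the vertices and assume that $e=(1,0)$. We write $u_{12}$ and $u_{13}$ for the fractional colorings on the edges joining $1$ to $2$ and to $3$. Set
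\[
\gamma=2^{-13}\beta^5\Phi(\beta/8),\qquad\beta'=\gamma^2/32,\qquad n=\lceil16M^3/\gamma^2\rceil.
\]
Apply Proposition \ref{P: planar} with density $\beta/8$ and color set $[M]^{3n}$, obtaining $L=\CT(M/\beta)$ and the measures $\lambda_\chi$. Let $Q=\lfloor c\beta N/L\rfloor$ for a small absolute constant $c>0$. If $C_1$ is large enough, then $Q\geq1$ and $N/Q\ll L/\beta$.

\smallskip
\noindent\textbf{Step 1: A measure on corners in the planes $x_0=\mathrm{const}$.}
For $p=(i,j)\in\Z^2$ put $\bv(p)=(0,-i-j,i,j)\in X$. Choose $\bx\in X_N$ and $q\in[Q]$ uniformly and independently, and let $\bx_p=\bx+q\bv(p)$ for $p\in[L]^2$. For each $p$ independently, draw $n$ independent samples from each of the three distributions $u_{12}(\bx_p)$, $u_{13}(\bx_p)$ and $\rho(\bx_p)$. Let $\chi(p)\in[M]^{3n}$ be the list of these samples.

For $\bz\in X$ and $d\in\Z$ write
\[
\bz'=(z_0,\,z_1-d,\,z_2+d,\,z_3),\qquad\bz''=(z_0,\,z_1-d,\,z_2,\,z_3+d),
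\]
and define a measure on pairs $(\bz,d)$ by
\begin{equation}\label{E: mu}
\mu(\bz,d)=\one(\bz,\bz',\bz''\in X_N)\E_{\bx,q,\chi}\lambda_\chi\{(p,j):\bx_p=\bz,\ qj=d\}.
\end{equation}
It has three properties.
\begin{enumerate}[(a)]
\item The image of $\mu$ under each of the maps $(\bz,d)\mapsto\bz,\bz',\bz''$ is at most $\nu_N$.
\item If $S\subseteq X_N$ and $\nu_N(S)\geq\beta/2$, then $\mu(\bz,\bz',\bz''\in S)\geq\frac\beta8\Phi(\beta/8)$.
\item If $v$ is one of $u_{12},u_{13},\rho$, then $\int\|v(\bz)-v(\bz')\|_1\,d\mu\leq2\sqrt{M/n}$, and the same holds with $\bz''$ in place of $\bz'$.
\end{enumerate}
Property (a) follows from Proposition \ref{P: planar}(i), because each $\bx_p$ takes any given value with probability at most $1/|X_N|$. For (b), the set $\{p:\bx_p\in S\}$ has expected density at least $\beta/2-O(QL/N)\geq\beta/4$ in $[L]^2$. With probability at least $\beta/8$ its density is at least $\beta/8$, and then Proposition \ref{P: planar}(ii) applies whatever $\chi$ is. For (c), let $\widehat v_p$ be the empirical distribution of the $n$ samples from $v(\bx_p)$. By the Cauchy--Schwarz inequality, $\E\|\widehat v_p-v(\bx_p)\|_1\leq\sqrt{M/n}$. The function $p\mapsto\widehat v_p$ is constant on monochromatic corners, so (c) follows from the triangle inequality and Proposition \ref{P: planar}(i).

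For $i\in[M]$ and a fractional coloring $v$ attached to $e$, define
\[
F_i(\bz)=\sum_{c:\,c_e=i}g(c)\prod_{f\neq e}u_f^{c_f}(\bz)\in[0,1],\qquad
I(v)=\int\sum_{i\in[M]}v^i(z_1-d,z_0)F_i(\bz)\,d\mu(\bz,d).
\]
Thus $I(v)$ is the weight obtained when the color of $e$ is read from $v$ at $\bz'$ and the other five colors are read at $\bz$.

\smallskip
\noindent\textbf{Step 2: A lower bound for $I(u_e)$.}
Let $\xi\in[0,1]^{\CE}$ be uniformly random. For $\bz\in X$, let $c_f(\bz,\xi)$ be the least $i$ with $u_f^1(\bz)+\cdots+u_f^i(\bz)\geq\xi_f$. This color has distribution $u_f(\bz)$. Two distributions at $\ell^1$ distance $\eta$ produce different colors with probability at most $M\eta$. Let
\[
S_\xi=\{\bz\in X_N:g(c(\bz,\xi))\geq\beta/4\}.
\]
Since $\E_\xi g(c(\bz,\xi))=\Lambda_u(\bz)$, we have $\E_\xi\nu_N(S_\xi)\geq3\beta/4$. Hence $\nu_N(S_\xi)\geq\beta/2$ with probability at least $\beta/4$. By (b), the triples $(\xi,\bz,d)$ with $\bz,\bz',\bz''\in S_\xi$ have measure at least $2^{-5}\beta^2\Phi(\beta/8)$.

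Write $c,c',c''$ for the color patterns of $\bz,\bz',\bz''$. By (c), outside a set of triples of measure at most $4M\sqrt{M/n}\leq\gamma$ we have $c'_{13}=c_{13}$ and $c''_{12}=c_{12}$. The equalities $c'_{03}=c_{03}$, $c''_{02}=c_{02}$ and $c'_e=c''_e$ always hold. Let $c^*$ be the pattern $c$ with $c_e$ replaced by $c'_e$. Outside the exceptional set,
\[
g(c^*)=g_0(c)\,g_1(c)\,g_2(c')\,g_3(c'')\geq g(c)g(c')g(c'').
\]
For fixed $(\bz,d)$ the six coordinates of $c^*$ are independent, so $I(u_e)=\int\E_\xi g(c^*)\,d\mu$. Therefore
\[
I(u_e)\geq(\beta/4)^3\cdot2^{-5}\beta^2\Phi(\beta/8)-\gamma=3\gamma.
\]

On the other hand, (c) and (a) give
\[
I(\rho)\leq\int\Lambda_{\widetilde u}(\bz)\,d\mu+2\sqrt{M/n}\leq\E_{X_N}\Lambda_{\widetilde u}+\gamma.
\]
Suppose from now on that (i) fails. Then $I(\rho)\leq2\gamma$, and so $I(u_e)-I(\rho)\geq\gamma$.

\smallskip
\noindent\textbf{Step 3: The dual function is simple.}
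Define
\[
D^i(s,t)=\frac{|X_N|}{2N+1}\sum_{\substack{(\bz,d):\\ z_1-d=s,\ z_0=t}}\mu(\bz,d)F_i(\bz).
\]
Property (a) for $\bz'$ gives $0\leq D^i\leq w_N$. Also $I(v)=\kappa_N\E_{s,t\in[\pm N]}\langle v,D\rangle$, whence
\begin{equation}\label{E: D correlates}
\E_{s,t\in[\pm N]}\langle u_e-\rho,D\rangle(s,t)\geq\gamma/2.
\end{equation}
Expanding \eqref{E: mu}, we have
\[
D^i(s,t)=\frac1{(2N+1)Q}\sum_\chi\sum_{(p,j)}\lambda_\chi(p,j)\sum_{z_1\in[\pm N]}D^i_{\chi,p,j,z_1}(s,t).
\]
Here $\chi$ runs over all $M^{3nL^2}$ colorings of $[L]^2$, and
\[
D^i_{\chi,p,j,z_1}(s,t)=\one(q\in[Q])\sum_{r\in[\pm N]}F_i(\bz)\,\one(\bx,\bz,\bz',\bz''\in X_N)\,\PP(\chi\mid\bx,q),
\]
with
\[
d=z_1-s,\qquad q=d/j,\qquad\bz=(t,\,z_1,\,r,\,-z_1-r-t),\qquad\bx=\bz-q\bv(p).
\]

Fix $\chi,p,j,z_1$. Then $d$ and $q$ are functions of $s$ alone. For those $s$ with $q\in[Q]$, each of the points $\bx,\bz,\bz',\bz''$ and $\bx_{p'}$, $p'\in[L]^2$, has the form
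\[
\bigl(t,\ \sigma_1(s),\ r+\sigma_2(s),\ -(r+t)+\sigma_3(s)\bigr)
\]
for some integer-valued maps $\sigma_1,\sigma_2,\sigma_3$, which we extend arbitrarily to the other values of $s$. The probability $\PP(\chi\mid\bx,q)$ is a product of $nL^2$ coordinates of each of $u_{12}$, $u_{13}$ and $\rho$, evaluated at the points $\bx_{p'}$. We sort the factors as follows.
\begin{itemize}
\item $F_i(\bz)$ is a function of $(t,r)$.
\item The factors from $u_{12}$ are functions of $(s,r)$.
\item The factors from $u_{13}$ are functions of $(s,r+t)$.
\item The indicators split into $\one_{[\pm N]}(t)$, functions of $(s,r)$, and functions of $(s,r+t)$.
\item The factors from $\rho$ have the form $\rho^k(\sigma_1(s),t)$ and do not depend on $r$.
\end{itemize}
By Lemma \ref{L: simple}, the function $D^i_{\chi,p,j,z_1}$ is $(4N+1)B^{nL^2}$-simple. Each $\lambda_\chi$ has total mass at most $1$, so $D$ is $B_2$-simple with
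\[
B_2=\frac{4N+1}{Q}(M^3B)^{nL^2}\leq(2B)^{\CT(M/\beta)}.
\]
Now \eqref{E: D correlates} and Lemma \ref{L: decrement}, with $\delta=\gamma/2$, give (ii).
\end{proof}

\section{Leaving the hyperplane}\label{S: leaving}

Once all six fractional colorings are simple, the average of $\Lambda$ over $X_N$ can be recovered from averages over full four-dimensional boxes. Note that the point $\bn$ in (ii) below need not lie in $X$.

\begin{proposition}\label{P: leaving}
Let $M\in\N$, $B\geq1$ and $\eps\in(0,1/2]$. There exists $C_2=\CT(MB/\eps)$ such that the following holds. Let $N\geq2^{C_2}$ and $N'=\lfloor N^{1/C_2}\rfloor$. Let $g$ be a weight, and let $\rho=(\rho_e)_{e\in\CE}$ be $B$-simple fractional colorings. Then there is a random pair $(\bx,q)\in X\times\N$, taking finitely many values, such that:
\begin{enumerate}[(i)]
\item for every $\bn\in X_{N'}$, the distribution of $\bx+q\bn$ is $\eps$-close to $\nu_N$;
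\item for every $\bn\in[\pm N']^4$, we have $|\E\Lambda_\rho(\bx+q\bn)-\E_{X_N}\Lambda_\rho|\leq\eps$.
\end{enumerate}
\end{proposition}

\subsection{Approximation by phases}

An \emph{elementary function} is a function $a(s)b(t)e(\theta(s)t)$ on $\Z^2$, where $a,b:\Z\to\C$ are $1$-bounded and $\theta:\Z\to\R/\Z$ is arbitrary.

\begin{lemma}\label{L: elementary}
Let $B\geq1$ and $\eta\in(0,1]$. For every $B$-simple $\phi$ and every $N$, there is a sum $\phi'$ of $\lceil4(B/\eta)^4\rceil$ elementary functions such that $\E_{[\pm N]^2}|\phi-\phi'|\leq\eta$.
\end{lemma}

\begin{proof}
Put $\phi_0=\phi/B$ and $\eta_0=\eta/B$. All averages in $s,s',t$ are over $[\pm N]$. Let $f:[\pm N]^2\to\C$ be $1$-bounded. In the notation of Definition \ref{D: simple}, the Cauchy--Schwarz inequality in $(t,\omega)$ gives
\[
|\E f\phi_0|^2\leq\E_{s,s',t}f(s,t)\overline{f(s',t)}\ \E_\omega G(s,\omega)G(s',\omega)H(s,T^t\omega)H(s',T^t\omega).
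\]
The permutation $T$ acts unitarily on $L^2(\Omega)$. Expanding in an orthonormal eigenbasis, we see that for fixed $s,s'$ the average over $\omega$ equals $\sum_\theta c_\theta e(\theta t)$ with $\sum_\theta|c_\theta|\leq1$. Choosing the best $s'$, and then the best $\theta$ for each $s$, we obtain an elementary function $\zeta$ with $\E f\zeta\geq|\E f\phi_0|^2$.

Let $\mathcal K$ be the convex hull of the elementary functions, restricted to $[\pm N]^2$. It is compact, and the minimax theorem gives
\[
\min_{\psi\in\mathcal K}\E|\phi_0-\eta_0^{-1}\psi|=\max_f\min_{\psi\in\mathcal K}\operatorname{Re}\E f(\phi_0-\eta_0^{-1}\psi)\leq\max_{\delta\geq0}(\delta-\eta_0^{-1}\delta^2)=\eta_0/4.
\]
Write the optimal $\psi$ as the expectation of a random elementary function. The average of $J=\lceil4\eta_0^{-4}\rceil$ independent copies has expected $L^2$ distance at most $J^{-1/2}\leq\eta_0^2/2$ from $\psi$. So there are elementary functions $\zeta_j$ with $\E|\phi-\frac{B}{\eta_0J}\sum_{j\leq J}\zeta_j|\leq\eta$. The coefficient $B/(\eta_0J)$ is at most $1$ and can be absorbed into the $\zeta_j$.
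\end{proof}

A \emph{phase product} is a function on $\Z^4$ of the form
\begin{equation}\label{E: product}
\Pi(\by)=\prod_{i=0}^3f_i(y_i)\prod_{(a,b)\in\CE}e(\theta_{ab}(y_a)y_b),
\end{equation}
with each $f_i$ being $1$-bounded. For $h\in\Z$, put
\[
\Sigma_N(\Pi;h)=\frac1{|X_N|}\sum_{\substack{\by\in[\pm N]^4\\ y_0+y_1+y_2+y_3=h}}\Pi(\by).
\]
For $Y\subseteq[\pm N]$ and $\theta:\Z\to\R/\Z$, we measure the additive structure of $\theta$ on $Y$ by
\[
\CA_N(Y,\theta)=\E_{k\in[\pm2N]}\ \sup_{\xi\in\R/\Z}\Bigl|\E_{s\in[\pm N]}\one_Y(s)e(k\theta(s)+\xi s)\Bigr|.
\]

\subsection{Phases without additive structure}

The next lemma is the only place where the particular orientation $\CE$ matters.

\begin{lemma}\label{L: negligible}
Let $\Pi$ be as in \eqref{E: product}, let $(a,b)\in\CE$, and suppose that $f_a$ is supported on $Y\subseteq[\pm N]$. Then $|\Sigma_N(\Pi;h)|^2\ll\CA_N(Y,\theta_{ab})$ for all $h\in\Z$.
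\end{lemma}

\begin{proof}
We may assume that every $f_i$ is supported on $[\pm N]$. Since $a\in\{1,2,3\}$, there is a unique vertex $c$ with $(c,a)\in\CE$. Let $d$ be the vertex other than $a,b,c$. Let $\Pi'$ be $\Pi$ with the factors $f_a$, $f_d$ and the phase on the edge between $a$ and $d$ deleted. The Cauchy--Schwarz inequality in $(y_a,y_d)$ gives
\[
|\Sigma_N(\Pi;h)|^2\ll N^{-4}\sum_{y_a\in Y}\sum_{y_d\in\Z}\Bigl|\sum_{y_b+y_c=h-y_a-y_d}\Pi'(\by)\Bigr|^2=N^{-4}\sum_{k\in[\pm2N]}\sum_{y_c\in[\pm N]}U(k,y_c),
\]
where
\[
U(k,y_c)=\sum_{y_a\in Y}\sum_{y_b\in[\pm N]}\Pi'(\by+k\be_b-k\be_c)\overline{\Pi'(\by)},\qquad y_d=h-y_a-y_b-y_c.
\]
It suffices to show that $|U(k,y_c)|\ll Nm_k$, where $m_k=\sup_\xi|\sum_{s\in Y}e(k\theta_{ab}(s)+\xi s)|$.

Fix $k$ and $y_c$. In the summand, the edge $(a,b)$ contributes $e(k\theta_{ab}(y_a))$. The edge $(c,a)$ contributes $e(\xi_0y_a)$ with the constant frequency $\xi_0=\theta_{ca}(y_c-k)-\theta_{ca}(y_c)$. The functions $f_b,f_c$ and the edge between $b$ and $c$ contribute a $1$-bounded function of $y_b$. Two edges at $d$ remain, and there are two cases.

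If $b\neq0$, then $d=0$ and these edges are $(b,0)$ and $(c,0)$. For fixed $y_b$ they contribute a linear phase in $y_0$, hence a linear phase in $y_a$. So the sum over $y_a$ has modulus at most $m_k$.

If $b=0$, then these edges are $(d,b)$ and $(d,c)$. They contribute $e(k\theta_{db}(y_d)-k\theta_{dc}(y_d))$, which is a function of $y_a+y_b$. Thus
\[
U(k,y_c)=\sum_{y_a,y_b}\one_Y(y_a)e(k\theta_{ab}(y_a)+\xi_0y_a)\,h_1(y_b)\,h_2(y_a+y_b)
\]
for some $1$-bounded $h_1,h_2$ supported on $[\pm2N]$. By Fourier inversion and Parseval's identity, this has modulus at most $m_k\|h_1\|_{\ell^2}\|h_2\|_{\ell^2}\ll Nm_k$.
\end{proof}

\subsection{Phases with additive structure}

\begin{lemma}\label{L: linearize}
There exists an absolute constant $C$ such that the following holds. Let $\delta\in(0,1/2]$, $\sigma=\exp(-\delta^{-C})$ and $N\geq\exp(1/\sigma)$. If $\CA_N(Y,\theta)\geq\delta$, then there are $q,N'\in\N$ with $N'\geq N^\sigma$ and $qN'\leq N^{1-\sigma}$ such that
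\[
\E_{s\in[\pm N]}\E_{n\in[\pm N']}\one\bigl(s+qn\in Y,\ \|q\theta(s+qn)-q\theta(s)\|\leq1/N'\bigr)\geq\sigma.
\]
\end{lemma}

\begin{proof}
If $f$ is supported on $[\pm N]$, then $|\sum_sf(s)e(\xi s)|^4\leq(4N+1)\|f*f\|_{\ell^2}^2$. Applying this to $f=\one_Ye(k\theta)$ and using H\"older's inequality, we get
\[
\sum_{\substack{s_1,\ldots,s_4\in Y\\ s_1+s_2=s_3+s_4}}\ \E_{k\in[\pm2N]}e\bigl(k(\theta(s_1)+\theta(s_2)-\theta(s_3)-\theta(s_4))\bigr)\gg\delta^4N^3.
\]
So $\gg\delta^4N^3$ of these quadruples have $\|\theta(s_1)+\theta(s_2)-\theta(s_3)-\theta(s_4)\|\ll\delta^{-4}/N$. Represent $\theta(s)$ in $[0,1)$, and let
\[
\Gamma=\{(s,\lfloor N\theta(s)\rfloor):s\in Y\}\subseteq\Z^2.
\]
On the corresponding quadruples in $\Gamma$, the vector $\gamma_1+\gamma_2-\gamma_3-\gamma_4$ takes $O(\delta^{-4})$ values. By the Cauchy--Schwarz inequality no value is taken more often on $\Gamma^4$ than zero, so zero is taken $\gg\delta^8N^3$ times. Theorem \ref{T: Freiman} gives a proper progression $P$ of rank at most $\delta^{-O(1)}$ such that $\Gamma'=\Gamma\cap P$ satisfies
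\[
|\Gamma'|\geq\delta_1N,\qquad|\Gamma'|\geq\delta_1|P|,\qquad\text{where }\delta_1=\exp(-\delta^{-O(1)}).
\]

Let $\ell$ be the length of the longest side of $P$, and let $v=(q_0,\lambda)$ be its step. Then $\ell\geq N^{\delta^{O(1)}}$, and for $C$ large $\ell$ exceeds any fixed power of $1/\delta_1$. The set $P$ is a disjoint union of arithmetic progressions of length $\ell$ and step $v$. One of them contains at least $\delta_1\ell$ points of $\Gamma'$, and these points have distinct first coordinates in $[\pm N]$. After replacing $v$ by $-v$ if necessary, we conclude that $0<q_0\ll N/(\delta_1\ell)$.

By \eqref{E: Heilbronn}, choose $1\leq k\leq\ell^{1/2}$ with $\|k^2q_0\lambda/N\|\ll\ell^{-1/6}$. Set $q=kq_0$ and $N'=\lfloor\ell^{1/20}\rfloor$. Then $N'\geq N^\sigma$ and $qN'\leq N\ell^{-1/3}\leq N^{1-\sigma}$. If $\gamma=(s,t)$ and $\gamma+nkv$ both lie in $\Gamma'$, with $|n|\leq N'$, then $s+qn\in Y$ and
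\[
\|q\theta(s+qn)-q\theta(s)\|\leq N'\|k^2q_0\lambda/N\|+q/N\leq1/N'.
\]
It remains to count such pairs $(\gamma,n)$. Since $k\leq\ell/N'$, we can partition $P$ into at most $2|P|/N'$ progressions of step $kv$ and length at most $N'$. By the Cauchy--Schwarz inequality, the number of pairs is at least $|\Gamma'|^2N'/(2|P|)\geq\delta_1^2NN'/2$, which is enough.
\end{proof}

\subsection{Passing to subprogressions}

We first prove Proposition \ref{P: leaving} for phase products.

\begin{lemma}\label{L: products}
Let $J\in\N$ and $\eta\in(0,1/2]$. There exists $C_3=\CT(J/\eta)$ such that the following holds. Let $N\geq2^{C_3}$ and $N'=\lfloor N^{1/C_3}\rfloor$, and let $\Pi_1,\ldots,\Pi_J$ be phase products. Then there is a random pair $(\bx,q)\in X\times\N$, taking finitely many values, such that $\bx+q\bn$ has distribution $\eta$-close to $\nu_N$ for all $\bn\in X_{N'}$, and
\[
\E\Pi_j(\bx+q\bn)=\E_{X_N}\Pi_j+O(\eta)\qquad\text{for all }j\in[J]\text{ and }\bn\in[\pm N']^4.
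\]
\end{lemma}

\begin{proof}
Let $\delta=\eta^2$, let $\sigma$ be as in Lemma \ref{L: linearize}, and let $r_0=\lceil48J/(\sigma\eta)\rceil$. All radii $N_r$ below are at least $N^{\sigma^{r_0}}$. By taking $C_3$ large, we may therefore assume that they exceed any prescribed quantity $\CT(J/\eta)$.

A \emph{box} is a triple $(\bx,q,N_*)$ with $\bx\in X$ and $q,N_*\in\N$. On a box we work with the functions $\bn\mapsto\Pi_j(\bx+q\bn)$. These are again phase products, with $\theta_{ab}$ replaced by $s\mapsto q\theta_{ab}(x_a+qs)$. To \emph{refine} the box with parameters $(q',N_*')$ means to choose $\bx'\in X_{N_*}$ uniformly and pass to $(\bx+q\bx',qq',N_*')$. To a box we associate the distribution of $\bx+q\bn$ with $\bn$ uniform in $X_{N_*}$. After averaging over $\bx'$, a refinement changes this distribution by $O(q'N_*'/N_*)$ in total variation.

\smallskip
\noindent\textbf{Step 1: Removing additive structure.}
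We start from the box $(\mathbf 0,1,N)$ and refine it at most $r_0$ times. Suppose that after $r$ refinements the radius is $N_r$. For each of the $6J$ current maps $\theta=\theta_{ab}$, choose a set $\Xi\subseteq\R/\Z$ with $|\Xi|\leq r$ that minimizes $\nu_{N_r}(x_a\in Y_\theta)$, where
\[
Y_\theta=\{s\in[\pm N_r]:\|\theta(s)-\xi\|>1/N_r\text{ for all }\xi\in\Xi\}.
\]
Let $Z_r\in[0,6J]$ be the sum of these minima. If $\CA_{N_r}(Y_\theta,\theta)<\delta$ for all $\theta$, we call the box \emph{regular} and stop. Otherwise we apply Lemma \ref{L: linearize} to one offending pair $(Y_\theta,\theta)$, and refine with the resulting parameters $(q',N_{r+1})$.

To estimate $Z_{r+1}$, use for each map the set $q'\Xi\cup\{q'\theta(x'_a)\}$. Since $q'/N_r\leq1/N_{r+1}$, a point $n$ can belong to the new exceptional set only if
\[
x'_a+q'n\in Y_\theta\cup(\Z\setminus[\pm N_r])\qquad\text{and}\qquad\|q'\theta(x'_a+q'n)-q'\theta(x'_a)\|>1/N_{r+1}.
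\]
The first condition has probability at most $\nu_{N_r}(x_a\in Y_\theta)+O(N_r^{-\sigma})$. For the offending map, Lemma \ref{L: linearize} and \eqref{E: single marginal} show that with probability at least $\sigma/4$ the first condition holds and the second fails. So, conditionally on the current box,
\[
\E Z_{r+1}\leq Z_r-\sigma/4+O(JN_r^{-\sigma})\leq Z_r-\sigma/8.
\]
The expected number of refinements is therefore at most $48J/\sigma$. By Markov's inequality, we end at a regular box with probability at least $1-\eta$. The distribution associated with the final box, averaged over the process, is $\eta/2$-close to $\nu_N$.

\smallskip
\noindent\textbf{Step 2: Almost periods on a regular box.}
Fix a regular box of radius $N_*$, and let $\Pi$ be one of its $J$ phase products. For each edge $(a,b)$ in turn, restrict $y_a$ to the complement of $Y_{\theta_{ab}}$. By Lemma \ref{L: negligible}, this changes $\Sigma_{N_*}(\Pi;h)$ by $O(\eta)$, uniformly in $h$. Each complement can be partitioned into $O(r_0/\eta)$ sets on which $\theta_{ab}$ is within $\eta/N_*$ of a constant $\xi$. On such a set, $e(\theta_{ab}(y_a)y_b)=e(\xi y_b)+O(\eta)$. Hence, uniformly in $h$,
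\[
\Sigma_{N_*}(\Pi;h)=\frac1{|X_{N_*}|}\sum_{m\leq J_1}f_{m,0}*f_{m,1}*f_{m,2}*f_{m,3}(h)+O(\eta),
\]
where $J_1\ll(r_0/\eta)^6$ and the $f_{m,i}$ are $1$-bounded and supported on $[\pm N_*]$.

For $|h|\leq N_*$ these convolutions can be computed in $\Z/p\Z$ with $p=10N_*$. With the normalized Fourier transform, the $m$-th one equals
\[
p^3\sum_{\xi\in\Z/p\Z}\widehat f_{m,0}(\xi)\widehat f_{m,1}(\xi)\widehat f_{m,2}(\xi)\widehat f_{m,3}(\xi)\,e(\xi h/p),
\]
and $\sum_\xi|\widehat f_{m,1}\widehat f_{m,2}\widehat f_{m,3}|\leq1$. Call $\xi$ \emph{large} if $|\widehat f_{m,0}(\xi)|\geq\eta/J_1$ for some $m$ and some $\Pi$. By Parseval's identity there are at most $r_1=\CT(J/\eta)$ large frequencies. If $|h|\leq N_*$ and $\|\xi h/p\|\leq\eta/J_1$ for all large $\xi$, then
\begin{equation}\label{E: almost period}
\Sigma_{N_*}(\Pi;h)=\Sigma_{N_*}(\Pi;0)+O(\eta).
\end{equation}
Dirichlet's theorem gives $1\leq q'\leq N_*^{1/2}$ with $\|q'\xi/p\|\ll N_*^{-1/(2r_1)}$ for all large $\xi$. If $C_3$ is large enough, then $N'\leq N_*^{1/(4r_1)}$, and \eqref{E: almost period} holds for all $h\in q'\cdot[\pm4N']$. For $\bn\in[\pm N']^4$ we obtain
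\[
\E_{\bx'\in X_{N_*}}\Pi(\bx'+q'\bn)=\Sigma_{N_*}\bigl(\Pi;q'(n_0+\cdots+n_3)\bigr)+O(q'N'/N_*)=\E_{X_{N_*}}\Pi+O(\eta).
\]

Finally, refine each regular box with parameters $(q',N')$, and each other final box with parameters $(1,N')$. Let $(\bx,q,N')$ be the resulting box. Conditionally on the box reached in Step 1, for each fixed $\bn\in X_{N'}$ the point $\bx+q\bn$ has distribution $O(N_*^{-1/4})$-close to the one associated with that box. Both conclusions now follow by averaging over the process in Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P: leaving}]
List the edges as $e_1,\ldots,e_6$. For $k=1,\ldots,6$ in turn, use Lemma \ref{L: elementary} to approximate each $\rho_{e_k}^i$ by a sum $\phi_k^i$ of $J_k$ elementary functions, with mean error at most $\eps/(100M^6J_1\cdots J_{k-1})$ on $[\pm N]^2$. Let $\Lambda'$ be obtained from $\Lambda_\rho$ by replacing each $\rho^i_{e_k}$ with $\phi_k^i$. It is a sum of $J=M^6J_1\cdots J_6\leq(MB/\eps)^{O(1)}$ phase products. Telescoping gives
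\[
|\Lambda_\rho(\by)-\Lambda'(\by)|\leq\sum_{k=1}^6R_k(\by),\qquad R_k=M^5J_1\cdots J_{k-1}\sum_{i\in[M]}|\rho^i_{e_k}-\phi_k^i|.
\]
The function $R_k$ depends only on the two coordinates in $e_k$. It is at most $2J$ everywhere, and $\E_{X_N}R_k\leq\eps/60$ by \eqref{E: pair marginal}.

Apply Lemma \ref{L: products} to these phase products with $\eta=c\eps/J$, where $c>0$ is a small absolute constant. This gives (i), and also $|\E\Lambda'(\bx+q\bn)-\E_{X_N}\Lambda'|\leq\eps/2$ for $\bn\in[\pm N']^4$. Any two coordinates $n_a,n_b$ of such an $\bn$ extend to a point of $X_{N'}$, by taking the other two to be $-n_a,-n_b$. Hence $\E R_k(\bx+q\bn)\leq\eps/60+2J\eta\leq\eps/30$. Adding up the errors gives (ii).
\end{proof}

\section{Proof of Theorem \ref{T: main}}\label{S: proof}

The map $(x,y,z)\mapsto(-x-y-z,x,y,z)$ sends a subset of $[N]^3$ of density $\alpha$ to a subset of $X_{3N}$ of density at least $\alpha/343$. So it suffices to show that if $\alpha\in(0,1/2]$ and $A\subseteq X$ is corner-free with $\nu_N(A)\geq\alpha$, then $N=\CT(1/\alpha)$.

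\subsection{The potential function}

Let $\beta_0=2^{-18}\alpha^5$. Define $\beta_{i+1}=\beta_i'$ by Proposition \ref{P: one edge} for $0\leq i\leq5$, and set
\[
\beta=\beta_6,\qquad\kappa=2^{-30}\alpha\beta^2,\qquad M=2^{\lceil1/(\beta\kappa)\rceil+1},\qquad\eps=\frac{\kappa\beta^3}{2^{30}M}.
\]
Each of $1/\beta$, $1/\kappa$, $M$ and $1/\eps$ is $\CT(1/\alpha)$. We can choose $M$ after $\beta$ because the number $\beta'$ in Proposition \ref{P: one edge} does not depend on $M$.

A \emph{state} consists of a radius $N$, a corner-free set $A\subseteq X$, colorings $\tau_e:\Z^2\to[M]$, and fractional colorings $\rho_e:\Z^2\to\Delta_M$, for $e\in\CE$. For each $l$, let $g_l$ be the conditional expectation of $\one_A$, with respect to $\nu_N$, given the colors $\tau_e$ of the three edges not containing $l$. We set $g_l=0$ on color triples of probability zero. This defines a weight $g$, and we write $g_l(\by)$ for the value of $g_l$ at the colors of $\by$. Thus $\Lambda_\tau(\by)=\prod_lg_l(\by)$, and $g_l(\by)$ does not depend on $y_l$. The \emph{potential} of the state is
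\[
\Psi=\E_{\bx\in X_N}\psi(\bx),\qquad\psi=\one_A-\frac\alpha4\sum_{l=0}^3(\one_A-g_l)^2-\kappa\sum_{e\in\CE}|\tau_e-\rho_e|^2.
\]
The first sum has mean at most $1$ and the second is at most $12$, so
\begin{equation}\label{E: potential}
\nu_N(A)-\alpha/2\leq\Psi\leq\nu_N(A)\leq1.
\end{equation}

\begin{proposition}[Increment]\label{P: increment}
There exists $C_4=\CT(1/\alpha)$, and for each $B\geq1$ there exists $C_5=\CT(B/\alpha)$, such that the following holds. Consider a state with $\Psi\geq\alpha/2$ and $N\geq2^{C_5}$, in which each $\rho_e$ is $B$-simple and each $\tau_e$ takes values in $[m]$, where $m\leq M/2$. Then there is a state with radius at least $N^{1/C_5}$ and with $(2B)^{C_4}$-simple fractional colorings, for which one of the following holds.
\begin{enumerate}[(I)]
\item Its colorings take values in $[m]$, and its potential is at least $\Psi+\eps$.
\item Its colorings take values in $[2m]$, and its potential is at least $\Psi+\beta\kappa$.
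\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: Replacing $\tau$ by $\rho$.}
We have $\nu_N(A)\geq\alpha/2$, and $\nu_N(A\cap\{g_l<\alpha/16\})\leq\alpha/16$ for each $l$. So all four $g_l$ are at least $\alpha/16$ on a set of measure at least $\alpha/4$, and $\E_{X_N}\Lambda_\tau\geq\beta_0$.

Apply Proposition \ref{P: one edge} to the six edges in turn, with parameters $\beta_0,\ldots,\beta_5$, each time trying to replace $\tau_e$ by $\rho_e$. If alternative (ii) occurs at some edge $e$, we change $\rho_e$ to $\rho'$ in the original state. This increases the potential by at least $\kappa\beta/M\geq\eps$ and gives (I). We may therefore assume that
\[
\E_{X_N}\Lambda_\rho\geq\beta.
\]

\smallskip
\noindent\textbf{Step 2: Passing to a random box.}
Let $N'$ and $(\bx,q)$ be given by Proposition \ref{P: leaving}, and let $N''=\lfloor N'/3\rfloor$. If $C_5$ is large enough, then $N'\geq N^{1/C_5}$, $N''\geq8/\beta$ and $2N''+1\geq(2N'+1)/4$.

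For each value of $(\bx,q)$, pull back $A$, $\tau$ and $\rho$ by the map $\by\mapsto\bx+q\by$. This gives a state of radius $N'$. Its set is corner-free, and its fractional colorings are $B$-simple by Lemma \ref{L: simple}(iii). Since conditional expectation minimizes the mean square error, its potential is at least
\[
\Psi_{\bx,q}=\E_{\bn\in X_{N'}}\psi(\bx+q\bn).
\]
As $|\psi|\leq2$, Proposition \ref{P: leaving}(i) gives
\begin{equation}\label{E: average potential}
\E\Psi_{\bx,q}\geq\Psi-4\eps.
\end{equation}

For the rest of the proof, $A,\tau,\rho,g_l,\Lambda$ denote the pulled-back objects, so the $g_l$ are still those of the original state. Averages over $\by$ are over $[\pm N'']^4$. By Proposition \ref{P: leaving}(ii), the expectation of $\E_\by\Lambda_\rho(\by)$ is at least $\beta-\eps\geq3\beta/4$. So $\E_\by\Lambda_\rho(\by)\geq\beta/2$ with probability at least $\beta/4$. It follows that one of the two events
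\[
\text{(a)}\quad\E_\by(\Lambda_\rho-\Lambda_\tau)(\by)\geq\beta/4,\qquad\qquad\text{(b)}\quad\E_\by\Lambda_\tau(\by)\geq\beta/4
\]
has probability at least $\beta/8$.

\smallskip
\noindent\textbf{Step 3: The event (a).}
Suppose that (a) holds for a given $(\bx,q)$. Telescoping over the edges, we find $e\in\CE$ and choices $u_f\in\{\tau_f,\rho_f\}$ such that
\[
\Bigl|\E_\by\sum_{i\in[M]}(\tau_e^i-\rho_e^i)(\by)F_i(\by)\Bigr|\geq\frac\beta{24},\qquad F_i=\sum_{c:\,c_e=i}g(c)\prod_{f\neq e}u_f^{c_f}\in[0,1].
\]
Fix the two coordinates outside $e$ so that this inequality persists. As a function of the remaining coordinates $(s,t)$, each $F_i$ is a sum of $M^5$ products of a $1$-bounded function of $s$ and a $1$-bounded function of $t$. Hence $D^i=\pm\frac12F_i\one_{[\pm N'']^2}$ is $M^5$-simple. We have $|D^i|\leq w_{N'}$, because $w_{N'}\geq2/3$ on $[\pm N'']^2$. For the right choice of sign,
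\[
\E_{s,t\in[\pm N']}\langle\tau_e-\rho_e,D\rangle(s,t)\geq\beta/768.
\]
Lemma \ref{L: decrement} gives a $(2B)^{\CT(1/\alpha)}$-simple replacement for $\rho_e$, after which the potential is at least $\Psi_{\bx,q}+\kappa\beta^2/(2^{23}M)$.

If (a) has probability at least $\beta/8$, we make this change whenever (a) holds, and otherwise keep the pulled-back state. By \eqref{E: average potential}, the expected potential is at least $\Psi-4\eps+16\eps$. Some value of $(\bx,q)$ then gives (I).

\smallskip
\noindent\textbf{Step 4: The event (b).}
Suppose that (b) holds for a given $(\bx,q)$. Since $A$ is corner-free, the product $\prod_l\one_A(\pi_l\by)$ vanishes off $X$, and its average is at most $1/(2N''+1)\leq\beta/8$. Telescoping between this product and $\prod_lg_l(\by)$, we find $l$ such that
\[
\Bigl|\E_\by\bigl(\one_A(\pi_l\by)-g_l(\by)\bigr)\prod_{k\neq l}h_k(\by)\Bigr|\geq\frac\beta{32},
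\]
where $h_k$ takes values in $[0,1]$ and does not depend on $y_k$. Fix $y_l$ so that the inequality persists. The three functions $h_k$ become functions on the three edges not containing $l$. By linearity in each of them, we may replace them with indicator functions of sets $Z_e\subseteq[\pm N'']^2$.

Since $3N''\leq N'$, each choice of $(y_k)_{k\neq l}\in[\pm N'']^3$ extends to exactly one point of $X_{N'}$. So the function $H=\prod_{e\not\ni l}\one_{Z_e}$ satisfies
\[
\bigl|\E_{X_{N'}}(\one_A-g_l)H\bigr|\geq4^{-3}\cdot\beta/32=2^{-11}\beta.
\]
Adding a suitable multiple of $H$ to $g_l$ therefore lowers its mean square distance from $\one_A$ by at least $2^{-22}\beta^2$. On these three edges, replace $\tau_e$ by the pair $(\tau_e,\one_{Z_e})$, viewed as a coloring with values in $[2m]$. Replace every $\rho_e$ by a constant. The potential of the resulting state is at least
\[
\Psi_{\bx,q}+2^{-24}\alpha\beta^2-12\kappa\geq\Psi_{\bx,q}+32\kappa.
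\]

If (b) has probability at least $\beta/8$, we make this change whenever (b) holds. The expected potential is then at least $\Psi-4\eps+4\beta\kappa\geq\Psi+\beta\kappa$, and some value of $(\bx,q)$ gives (II).
\end{proof}

\subsection{The iteration}

Start from the given $N$ and $A$, with every $\tau_e$ and $\rho_e$ equal to the constant color $1$. By \eqref{E: potential} we have $\Psi\geq\alpha/2$, and we may take $m=B=1$. Apply Proposition \ref{P: increment} for as long as its hypotheses hold.

The potential increases at every step and never exceeds $1$. So alternative (II) occurs at most $1/(\beta\kappa)$ times, and the condition $m\leq M/2$ is never violated. Since $\beta\kappa\geq\eps$, the total number of steps is less than $R=\lceil1/\eps\rceil$. The exponent $C_4$ does not depend on $B$, so throughout the iteration
\[
B\leq2^{(2C_4)^R}=\CT(1/\alpha).
\]
All the values of $C_5$ that occur are therefore bounded by a single number $C_6=\CT(1/\alpha)$.

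The iteration can stop only because the radius has dropped below $2^{C_6}$. The final radius is at least $N^{1/C_6^R}$, so
\[
N\leq2^{C_6^{R+1}}=\CT(1/\alpha).
\]
This proves Theorem \ref{T: main}. \qed

\end{document}
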